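\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\Ab}{\mathbf A}
\newcommand{\jb}{\mathbf j}
\newcommand{\qb}{\mathbf q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\beta_{\rm A}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[The second critical field]{The second critical field of the Ginzburg-Landau functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define the second critical field of the Ginzburg-Landau functional
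in a smooth simply connected planar domain, and we compute it up to
$o(\kappa^{-2})$ when the Ginzburg-Landau parameter $\kappa$ is large.
It differs from $\kappa$ by an oscillating term of order $\kappa^{-2}$,
which depends on the domain only through its area and perimeter. Above
this field the order parameter decays exponentially on the scale
$\kappa^{-1}$ away from the boundary. Below it the bulk density obeys
Abrikosov's law. The results of Pan, Almog, Sandier--Serfaty and
Fournais--Kachmar had located the transition up to $o(\kappa^{1/2})$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded, smooth and simply connected
domain. A superconducting cylinder with cross section $\Omega$, placed
in a uniform axial field of strength $H$, has the Ginzburg-Landau
energy
\begin{equation}\label{eq:GL}
\mathcal E(\psi,\Ab)=\int_\Omega\Big(|(\nabla-i\kappa H\Ab)\psi|^2
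-\kappa^2|\psi|^2+\frac{\kappa^2}2|\psi|^4
+(\kappa H)^2|\curl\Ab-1|^2\Big)dx\,,
\end{equation}
where $(\psi,\Ab)\in H^1(\Omega;\C)\times H^1(\Omega;\R^2)$. Here
$|\psi|^2$ is the density of Cooper pairs, $H\curl\Ab$ is the magnetic
field in the sample, and $\kappa$ is a material constant, which will be
large.

The first and third critical fields of \eqref{eq:GL} have precise
definitions and known asymptotics \cite{FH-b,SS-b}. The second one,
$H_{c_2}$, should be the field at which superconductivity leaves the
interior of $\Omega$ and survives only along $\partial\Omega$. Since
Abrikosov \cite{Ab}, it has been identified with $\kappa$ by a
computation in the whole plane. In a bounded domain $\psi$ is
non-trivial on both sides of the transition, and the lack of a
mathematical definition of $H_{c_2}$ is pointed out in
\cite{FH-jems,FK}. Decay away from the boundary is known for
$H-\kappa\gg\kappa^{-1}\ln\kappa$ \cite{Al,Pan}, and bulk
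superconductivity is known for $\kappa-H\geq c\,\kappa^{1/2}$, with any
fixed $c>0$ \cite{FK,SS}. Our purpose is to describe what happens in
between.

Fix a disc $\omega$ with $\overline\omega\subset\Omega$ and a number
$N\geq2$. We say that a minimizer of \eqref{eq:GL} is a \emph{bulk
state} if $\|\psi\|_{L^2(\omega)}\geq\kappa^{-N}$, and a \emph{surface
state} otherwise. As is customary for the third critical field, we
introduce a lower and an upper value,
\begin{equation}\label{eq:def}
\begin{aligned}
H_{c_2}(\kappa)&=\inf\{H\geq\kappa/2~:~\text{some minimizer is a surface state}\}\,,\\
\overline H_{c_2}(\kappa)&=\sup\{H\geq\kappa/2~:~\text{some minimizer is a bulk state}\}\,.
\end{aligned}
\end{equation}
Their asymptotics involves three universal constants $\alpha<0$, $S>0$
and $\gamma\in\R$, which are defined by a one dimensional problem in
Sections~\ref{s:1D} and~\ref{s:const}, and the phase
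\begin{equation}\label{eq:Phi}
\Phi(\kappa)=|\Omega|\,\kappa^2+\alpha\,|\partial\Omega|\,\kappa+\gamma\,.
\end{equation}
Our notation is as follows.
\begin{itemize}
\item $\{x\}$ is the element of $[-\pi,\pi)$ congruent to $x$ modulo
$2\pi$, and $x_+=\max(x,0)$.
\item $\langle\varphi\rangle_K$ is the mean value of $\varphi$ over the set $K$.
\item $a\ll b$ stands for $a/b\to0$ as $\kappa\to\infty$. The letters
$c$ and $C$ denote positive constants independent of $\kappa$, $H$ and
$(\psi,\Ab)$.
\end{itemize}

Our main result is the following.

\begin{thm}\label{thm:main}
As $\kappa\to\infty$, the fields in \eqref{eq:def} have the following
properties.
\begin{enumerate}
\item $0\leq\overline H_{c_2}(\kappa)-H_{c_2}(\kappa)=o(\kappa^{-2})$. A
different choice of $\omega$ and $N$ changes these fields by
$o(\kappa^{-2})$.
\item $\kappa^2\,|H_{c_2}(\kappa)-\kappa|\leq\pi S/|\partial\Omega|+o(1)$.
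\item Let $\epsilon\in(0,\pi)$. If $\kappa$ is restricted to the set where
\begin{equation}\label{eq:nonres}
|\{\Phi(\kappa)\}|\leq\pi-\epsilon\,,
\end{equation}
then
\begin{equation}\label{eq:main}
H_{c_2}(\kappa)=\kappa+\frac{S}{|\partial\Omega|}\,
\frac{\{\Phi(\kappa)\}}{\kappa^2}+o(\kappa^{-2})\,.
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
Condition \eqref{eq:nonres} keeps $\kappa$ away from the jumps of the
sawtooth function in \eqref{eq:main}. It is not needed in (1) and (2).
By (3), the constant in (2) is optimal for every $\Omega$.
\end{rem}

The next theorem describes the minimizers on the two sides of the
transition. The Abrikosov constant $\bA$ is recalled in \eqref{eq:beta}.

\begin{thm}\label{thm:sides}
There are positive constants $C$ and $\eta$ such that, for every
$\epsilon\in(0,\pi)$, the minimizers of \eqref{eq:GL} satisfy the following.
\begin{enumerate}
\item {\rm\bf Decay above $H_{c_2}$.} If $\kappa$ is large enough and
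$H\geq H_{c_2}(\kappa)+\epsilon\kappa^{-2}$, then
\[
|\psi(x)|\leq Ce^{-\eta\kappa\dist(x,\partial\Omega)}\quad\text{in }\Omega\,.
\]
\item {\rm\bf Abrikosov's law below $H_{c_2}$.} Let $\kappa\to\infty$
and $H/\kappa\to1$. Suppose either that $\kappa-H\gg\kappa^{-2}$, or
that \eqref{eq:nonres} holds and
$H\leq H_{c_2}(\kappa)-\epsilon\kappa^{-2}$. If $K\subset\Omega$ is a
square of side $\ell\gg\kappa^{-1}$ with
$\dist(K,\partial\Omega)\geq C\kappa^{-1}\ln\kappa$, then
\[
\langle|\psi|^2\rangle_K=\frac{1+o(1)}{\bA}\,\frac{H_{c_2}(\kappa)-H}{\kappa}\,,\qquad
\langle|\psi|^4\rangle_K=\frac{1+o(1)}{\bA}\Big(\frac{H_{c_2}(\kappa)-H}{\kappa}\Big)^2.
\]
\end{enumerate}
\end{thm}

\begin{rem}
At $H=\kappa$ the sample changes phase infinitely often as $\kappa$
grows. Indeed, under \eqref{eq:nonres}, the interior density is
exponentially small when $\{\Phi(\kappa)\}\leq-\epsilon$, and its mean
is asymptotic to $S\{\Phi(\kappa)\}/(\bA|\partial\Omega|\kappa^3)$ when
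$\{\Phi(\kappa)\}\geq\epsilon$.
\end{rem}

One step of the proof does not use minimality. Fix $x_0\in\Omega$ and
define the \emph{interior field} of a critical point by
$H_{\rm int}=H\curl\Ab(x_0)$.

\begin{thm}\label{thm:crit}
There are positive constants $C$, $\eta$ and $\kappa_0$ such that, for
$\kappa\geq\kappa_0$ and $H\geq\kappa/2$, every critical point of
\eqref{eq:GL} satisfies
\[
|\psi(x)|\leq C\Big(1-\frac{H_{\rm int}}\kappa\Big)_+^{1/2}
+Ce^{-\eta\kappa\dist(x,\partial\Omega)}\,,\qquad
\Big(1-\frac{H_{\rm int}}\kappa\Big)_+\leq2\Big(1-\frac H\kappa+\frac C{\kappa^2}\Big)_+.
\]
\end{thm}

\section{The transition from bulk to surface superconductivity}

\subsection{Earlier results}
Above the transition, Pan \cite{Pan} showed that the energy is carried
by the boundary when $H-\kappa\to\infty$, and Almog \cite{Al} obtained
decay for $H-\kappa\gg\kappa^{-1}\ln\kappa$. Such estimates rely on the
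gap between the lowest Landau level $\kappa H$ and $\kappa^2$, and the
rate of decay degenerates with this gap. The rate in
Theorems~\ref{thm:sides} and~\ref{thm:crit} is uniform. When
$H/\kappa>1$ is fixed, the boundary layer is described by a one
dimensional profile, by the work of Almog--Helffer \cite{AH} and
Correggi--Rougerie \cite{CR1,CR2}.

Below the transition, the bulk energy was found by Sandier--Serfaty
\cite{SS}. It was related to the lowest Landau level by Almog \cite{Al2}
and Aftalion--Serfaty \cite{AS}. For $H/\kappa\to1$, Fournais--Kachmar
\cite{FK} proved that
\[
\min\mathcal E=-E_1|\partial\Omega|\kappa-\frac{|\Omega|}{2\bA}(\kappa-H)_+^2
+o\big(\kappa+(\kappa-H)^2_+\big)
\]
with a universal constant $E_1>0$. The bulk term is lost in the
remainder when $\kappa-H\ll\kappa^{1/2}$. They also bounded $|\psi|$
away from the boundary by $C\max(|1-H/\kappa|^{1/2},\kappa^{-1+a})$,
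for any $a\in(0,1)$.

Kachmar \cite{K} proved Abrikosov's law for
$\kappa^{1/2}\ll\kappa-H\ll\kappa$, in squares of side at least of
order $\kappa^{-1/2}$ (and in smaller ones farther from the
transition). He raised the possibility that the vortices swell, and
merge into a giant vortex when $\kappa-H\ll\kappa^{1/2}$.
Theorem~\ref{thm:sides} rules this out for $\kappa-H\gg\kappa^{-2}$,
since the density is then uniform on all scales $\ell\gg\kappa^{-1}$.

\subsection{The method}
Our approach resembles the scheme by which Helffer and Kachmar \cite{HK} treat an
applied field that vanishes on a curve. They confine the order parameter
near the curve by an exponential estimate, and compare its energy with
translation invariant reduced energies, along the curve and in squares
away from it. They then extract local information on $\psi$ from
matching upper and lower bounds together with the equation. Here
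$\partial\Omega$ plays the role of the curve, and we use such a
comparison in squares for the bulk (Theorem~\ref{thm:tdl}).

In our range the bulk energy can be as small as $\kappa^{-4}$, while the
boundary energy is of order $\kappa$. We therefore never add the two.
Each region is compared with its own reduced problem, and the regions
are linked through the single number $H_{\rm int}$. The bulk is
superconducting when $H_{\rm int}<\kappa$ (Sections~\ref{s:decay}
and~\ref{s:bulk}). By Amp\`ere's law, $H_{\rm int}-H$ is proportional to
the net current in the boundary layer. This current vanishes to leading
order, and its next term is fixed by the integrality of the winding
number of $\psi$ (Sections~\ref{s:layer} and~\ref{s:quant}).

Several tools come from other works. The blow-up followed by a
projection on the lowest Landau level is from \cite{FH-jems,FK}. We
perform it with an exponential weight, and relative to the induced field
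instead of the applied one. Identity \eqref{eq:LM} is the splitting of
Lassoued--Mironescu \cite{LM}. The function $f^2(1-\theta)$ below is the
cost function of Correggi--Rougerie \cite{CR1,CR2}, and
Proposition~\ref{prop:X} adapts their lower bound. Physically,
\eqref{eq:main} is a Little--Parks effect \cite{LP}. The idea that the
surface layer carries persistent currents goes back at least to
\cite{FB}.

\section{The limiting problems}

\subsection{A one dimensional energy}\label{s:1D}
On $B^1=\{f\in H^1(\R_+;\R):tf\in L^2(\R_+)\}$, consider
\[
\mathcal E^{1D}_\alpha(f)=\int_0^\infty\Big(f'^2+(t+\alpha)^2f^2-f^2+\frac12f^4\Big)dt\,.
\]
The lowest Neumann eigenvalue $\lambda(\alpha)$ of
$-\frac{d^2}{dt^2}+(t+\alpha)^2$ has infimum $\Theta_0<1$. It tends to
$1$ as $\alpha\to-\infty$ and to $\infty$ as $\alpha\to+\infty$. The
functional has a minimizer $f_\alpha$, which is positive if
$\lambda(\alpha)<1$ and zero otherwise, and the minimum is continuous in
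$\alpha$ (see \cite[Sections~3.2 and~14.2]{FH-b}).

By the Euler--Lagrange equation, the minimum is $-\frac12\int f_\alpha^4$,
and we have $\int(t+\alpha)^2f_\alpha^2\leq\int f_\alpha^2$ and
$\int f_\alpha^4\leq(1-\lambda(\alpha))\int f_\alpha^2$. The first
inequality puts three quarters of the mass of $f_\alpha^2$ in an
interval of length $4$, so $(\int f_\alpha^2)^2\leq C\int f_\alpha^4$.
The second then gives $\int f_\alpha^4\leq C(1-\lambda(\alpha))_+^2$.
Hence the minimum tends to $0$ as $\alpha\to\pm\infty$, and its negative
infimum over $\alpha$ is attained.

We fix a minimizing pair $(\alpha,f)$ with $f>0$, and write
$v(t)=t+\alpha$. Then
\begin{equation}\label{eq:f}
-f''+(v^2-1+f^2)f=0\,,\qquad f'(0)=0\,,\qquad\int_0^\infty vf^2\,dt=0\,.
\end{equation}
In particular $\alpha<0$. Define
\[
p=\frac{f'}f\,,\qquad\theta(t)=\frac2{f(t)^2}\int_t^\infty vf^2\,.
\]
These functions satisfy
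\begin{equation}\label{eq:ptheta}
p'+p^2=v^2-1+f^2\,,\qquad\theta'+2p\theta=-2v\,,\qquad p(0)=\theta(0)=0\,.
\end{equation}

\begin{lem}\label{lem:1D}
On $[0,\infty)$ we have $0\leq\theta<1$ and $|p+v|+1-\theta\leq Cf^2$.
Moreover,
\begin{equation}\label{eq:gauss}
f(t+s)\leq f(t)\,e^{-s^2/2}\qquad(t\geq|\alpha|,\ s\geq0)\,.
\end{equation}
\end{lem}

\begin{proof}
The function $\varphi=f'+vf=(p+v)f$ is in $L^2$ and satisfies
$(e^{-v^2/2}\varphi)'=e^{-v^2/2}f^3$. Thus
\[
\varphi(t)=-\int_0^\infty e^{(v(t)^2-v(t+s)^2)/2}f(t+s)^3\,ds<0\,.
\]
So $p<-v$, which gives \eqref{eq:gauss}. The formula for $\varphi$ then
gives $|\varphi|\leq Cf^3$ for $t\geq|\alpha|$. Next, $f^2(1-\theta)$
tends to $0$ at infinity and has derivative $2f\varphi<0$. It is
therefore positive, and it is at most $Cf^4$ for $t\geq|\alpha|$. On
$[0,|\alpha|]$ both upper bounds hold by continuity. Finally,
$\theta\geq0$ is clear for $t\geq|\alpha|$, and for $t\leq|\alpha|$ it
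follows from $\theta f^2=-2\int_0^tvf^2$.
\end{proof}

\subsection{The constants $S$ and $\gamma$}\label{s:const}
Let $\mathcal L=-\frac{d^2}{dt^2}+v^2-1+3f^2$ in $L^2(\R_+)$, with the
Neumann condition. Since $f$ is a positive zero mode of
$\mathcal L-2f^2$, we have $\mathcal L\geq2f^2$. As its resolvent is
compact, $\mathcal L$ is positive and invertible. Set
$g=-\mathcal L^{-1}(2vf)$ and $V(t)=\frac12t^2+\alpha t$, and define
\begin{equation}\label{eq:S}
S=\int_0^\infty(f^2+2vfg)\,dt\,,\qquad
\gamma=-\frac{2\pi}S\int_0^\infty\big((f^2+2vfg)V+f'g\big)\,dt\,.
\end{equation}

\begin{lem}\label{lem:S}
The constant $S$ is positive, and
\[
S=\inf_{G\in C_c^\infty([0,\infty);\R)}\int_0^\infty f^2\big(1+4vG+G'^2+2f^2G^2\big)\,dt\,.
\]
\end{lem}

\begin{proof}
With $\varphi=fG$, the integral equals
$\int f^2+4\int vf\varphi+\langle\varphi,\mathcal L\varphi\rangle$ in
the sense of forms. These functions $\varphi$ are dense in $B^1$. The
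minimum over $B^1$ is attained at $g$ and equals $S$. Since
$(\theta f^2)'=-2vf^2$, we also have $\int4vf^2G=\int2\theta f^2G'$.
Therefore $S\geq\int f^2(1-\theta^2)>0$.
\end{proof}

\subsection{The lowest Landau level}
We identify $x\in\R^2$ with $z=x_1+ix_2$ and set
$\Ab_0(x)=\frac12(-x_2,x_1)$. Let $\mathcal H$ be the space of bounded
functions of the form $F(z)e^{-|z|^2/4}$ with $F$ entire. Let
$\mathcal T\subset\mathcal H$ be the subspace for which $F$ is of
exponential type. The operator
\[
\Pi w(z)=\frac1{2\pi}\int_{\C}e^{z\bar\zeta/2-|z|^2/4-|\zeta|^2/4}\,w(\zeta)\,d\zeta\,,
\]
where $d\zeta$ is Lebesgue measure, is a projection of $L^\infty$ onto
$\mathcal H$. It commutes with the magnetic translations
$\mathsf t_aw(z)=e^{i\im(\bar az)/2}w(z-a)$ (see \cite[Chapter~2]{Zhu}).
Its kernel is Hermitian and has modulus $(2\pi)^{-1}e^{-|z-\zeta|^2/4}$.
For $u\in\mathcal H$ and $K_R=(-R/2,R/2)^2$, it follows that
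$\Pi(\mathbf 1_{K_R}u)\in\mathcal T$ and
\begin{equation}\label{eq:cut}
|\Pi(\mathbf 1_{K_R}u)-\mathbf 1_{K_R}u|(z)\leq
C\|u\|_\infty\,e^{-\dist(z,\partial K_R)^2/8}\,.
\end{equation}
For $R\geq1$, the integral of the right side is at most $C\|u\|_\infty R$.

The next lemma is a variant of the Liouville argument in \cite{FH-jems}.

\begin{lem}\label{lem:Liou}\leavevmode
\begin{enumerate}
\item If $u$ and $(\nabla-i\Ab_0)u$ are bounded and
$-(\nabla-i\Ab_0)^2u=u$ in $\R^2$, then $u\in\mathcal H$.
\item Let $a_1,a_2\geq0$ and $a_1+a_2=1$. If $u\in\mathcal H$ and
$\Pi\big((a_1+a_2|u|^2)u\big)=0$, then $u=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The equation reads $(2\partial_z-\bar z/2)w=0$, where
$w=(2\partial_{\bar z}+z/2)u$ is bounded. So $e^{-|z|^2/4}w$ is
antiholomorphic and tends to $0$ at infinity. Hence $w=0$.

(2) Let $w=(a_1+a_2|u|^2)u$, $\mathcal N=w\bar u\geq0$ and
$\chi(z)=e^{-\epsilon|z|}$, with $0<\epsilon\leq1$. As $|w|$ is an
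increasing function of $|u|$, we have
$|w(z)||u(\zeta)|\leq\mathcal N(z)+\mathcal N(\zeta)$. Also,
\[
|\chi(z)-\chi(\zeta)|\,e^{-|z-\zeta|^2/4}\leq
C\epsilon\min\big(\chi(z),\chi(\zeta)\big)\,e^{-|z-\zeta|^2/8}\,.
\]
Using $\Pi w=0$ and $\Pi u=u$, we get
\[
\int\chi\mathcal N=\int w\,\overline{\big(\chi\,\Pi u-\Pi(\chi u)\big)}
\leq C\epsilon\int\chi\mathcal N<\infty\,.
\]
For small $\epsilon$ this forces $\mathcal N=0$.
\end{proof}

\subsection{The reduced bulk energy}
If $R^2\in2\pi\mathbb N$, then $\mathsf t_R$ and $\mathsf t_{iR}$
commute. Let $\mathcal H_R$ be the space of functions in $\mathcal H$
invariant under both. It has dimension $R^2/2\pi$ \cite{AS}. The
Abrikosov constant is
\begin{equation}\label{eq:beta}
\bA=\inf\Big\{\frac{\langle|w|^4\rangle_{K_R}}{\langle|w|^2\rangle_{K_R}^2}~:~
R^2\in2\pi\mathbb N,\ w\in\mathcal H_R\setminus\{0\}\Big\}\geq1\,.
\end{equation}
Equivalently, if $W(w)=\frac12|w|^4-|w|^2$, then $-1/(2\bA)$ is the
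infimum of $\langle W(w)\rangle_{K_R}$ over the same $R$ and $w$.

\begin{rem}
Di Fratta and Slastikov \cite{DS}, building on \cite{OA}, identify $\bA$
with the value $1.1596\ldots$ (rounded) of the triangular lattice. Our
proofs do not use this.
\end{rem}

We call $u\in\mathcal H$ a \emph{ground state} if
$\int_{\R^2}\big(W(u+\varphi)-W(u)\big)\geq0$ for all
$\varphi\in\mathcal T$.

\begin{thm}\label{thm:tdl}
Given $C_0>0$ and $\epsilon>0$, there is $R>0$ such that every ground
state with $\|u\|_\infty\leq C_0$ satisfies
\[
\big|\langle|u|^2\rangle_{K_R}-\bA^{-1}\big|
+\big|\langle|u|^4\rangle_{K_R}-\bA^{-1}\big|\leq\epsilon\,.
\]
\end{thm}

\begin{proof}
Let $R^2\in2\pi\mathbb N$. The constants below depend on $C_0$ but not
on $u$ or $R$.

{\bf Upper bound.} Fix $w$ in one of the spaces $\mathcal H_{R'}$ and
take $\varphi=\Pi(\mathbf 1_{K_R}(w-u))$. By \eqref{eq:cut}, $u+\varphi$
equals $w$ in $K_R$ and $u$ outside, up to a bounded error whose $L^1$
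norm is at most $C_wR$. Thus $\int_{K_R}W(u)\leq\int_{K_R}W(w)+C_wR$.

{\bf Lower bound.} Let $\tilde u$ be the extension of $u|_{K_R}$ that is
invariant under $\mathsf t_R$ and $\mathsf t_{iR}$. Then
$\Pi\tilde u\in\mathcal H_R$. In $K_R$, the difference
$\Pi\tilde u-u=\Pi(\tilde u-u)$ obeys the bound in \eqref{eq:cut}. Hence
\[
\int_{K_R}W(u)\geq\int_{K_R}W(\Pi\tilde u)-CR\geq-\frac{R^2}{2\bA}-CR\,.
\]

{\bf Conclusion.} Since $|w|$ is periodic and $w$ may be chosen almost
optimal, $\langle W(u)\rangle_{K_R}\to-1/(2\bA)$ as $R\to\infty$,
uniformly in $u$. A ground state also satisfies
$\int(|u|^2-1)u\bar\varphi=0$ for all $\varphi\in\mathcal T$. The choice
$\varphi=\Pi(\mathbf 1_{K_R}u)$ gives
$\langle|u|^4-|u|^2\rangle_{K_R}=O(R^{-1})$. These two facts prove the
theorem.
\end{proof}

\section{A priori estimates and blow-up}

Critical points of \eqref{eq:GL} are smooth on $\overline\Omega$ in a
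suitable gauge. We need two known facts about them.

\begin{prop}\label{prop:known}
There are constants $C$, $\kappa_0$ and $b_1\geq2$ such that, for
$\kappa\geq\kappa_0$, every critical point of \eqref{eq:GL} has the
following properties.
\begin{enumerate}
\item {\rm(\cite{GP})} If $H\geq b_1\kappa$, then $\psi=0$ and $\curl\Ab=1$.
\item {\rm(\cite{FH-ell}, see also \cite[Lemmas~2.1 and~2.2]{FK})} If
$H\geq\kappa/2$, then $|\psi|\leq1$ and
$|(\nabla-i\kappa H\Ab)\psi|\leq C\kappa$ in $\Omega$.
\end{enumerate}
\end{prop}

From now on $\kappa$ is large and $b=H/\kappa\in[\frac12,b_1]$. We pass
to the domain $U=\kappa\Omega$, replacing $(\psi,\Ab)$ by
$(\psi(\cdot/\kappa),H\Ab(\cdot/\kappa))$ without changing the names.
Write
\[
\nabla_\Ab=\nabla-i\Ab\,,\quad h=\curl\Ab\,,\quad\rho=|\psi|^2\,,\quad
\jb=\im(\bar\psi\,\nabla_\Ab\psi)\,,\quad d=\dist(\cdot,\partial U)\,.
\]
The energy becomes
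\begin{equation}\label{eq:scaled}
\mathcal E_0(\psi)+\kappa^2\int_U(h-b)^2\,,\qquad
\mathcal E_0(\psi)=\int_U\Big(|\nabla_\Ab\psi|^2-\rho+\frac12\rho^2\Big)\,.
\end{equation}
With $\nabla^\perp=(-\partial_2,\partial_1)$, critical points solve
\begin{equation}\label{eq:EL}
-\nabla_\Ab^2\psi=(1-\rho)\psi\,,\qquad-\kappa^2\nabla^\perp h=\jb\quad\text{in }U\,,
\end{equation}
together with $\nu\cdot\nabla_\Ab\psi=0$ and $h=b$ on $\partial U$,
where $\nu$ is the inward normal. In particular
\begin{equation}\label{eq:rho}
\tfrac12\Delta\rho=|\nabla_\Ab\psi|^2-\rho+\rho^2\quad\text{in }U\,,\qquad
\partial_\nu\rho=0\quad\text{on }\partial U\,.
\end{equation}
Proposition~\ref{prop:known} gives $|\psi|\leq1$ and
$|\nabla_\Ab\psi|\leq C$. Hence $|\nabla h|\leq C\kappa^{-2}$ and
$|h-b|\leq C\kappa^{-1}$. The parameter that governs the transition is
\begin{equation}\label{eq:delta}
\delta=1-h_*=1-\frac{H_{\rm int}}\kappa\,,\qquad\text{where }h_*=h(\kappa x_0)\,.
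\end{equation}

On a disc $D(x,R)\subset U$ we may use the \emph{radial gauge}
\begin{equation}\label{eq:gauge}
\Ab(x+y)=2\Ab_0(y)\int_0^1s\,h(x+sy)\,ds\,.
\end{equation}
In this gauge $\Ab$ is uniformly bounded in $C^1(D(x,1))$. Interior
elliptic estimates for the first equation in \eqref{eq:EL}, viewed as a
linear equation, give
\begin{equation}\label{eq:grad}
|\nabla_\Ab\psi(x)|\leq C\sup_{D(x,1)}|\psi|\qquad\text{if }d(x)\geq1\,.
\end{equation}

The next lemma allows us to blow up at points where $\psi$ is very
small. Its errors are small compared with the square of the amplitude.

\begin{lem}\label{lem:blow}
Consider critical points $(\psi_n,\Ab_n)$ with $\kappa_n\to\infty$,
discs $D(x_n,R_n)\subset\kappa_n\Omega$ with $R_n\to\infty$, and numbers
$\mu_n\in[e^{-R_n},1]$ and $\eta_n\in[0,1]$ with $\eta_n\to0$. Suppose that
\[
|\psi_n(x_n+y)|\leq C_0\,\mu_n\,e^{\eta_n|y|}\qquad(|y|<R_n)\,.
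\]
Take $x_n$ as the origin, use the gauge \eqref{eq:gauge}, and set
$u_n=\psi_n/\mu_n$ and $B_n=h_n(x_n)$. Along a subsequence, $B_n\to B$,
$\mu_n\to\mu$ and $u_n\to u$ in $C^1_{\rm loc}$. Here $|u|\leq C_0$,
$\nabla_{B\Ab_0}u$ is bounded, and
\begin{equation}\label{eq:limeq}
-\nabla_{B\Ab_0}^2u=(1-\mu^2|u|^2)u\quad\text{in }\R^2\,.
\end{equation}
Furthermore, let $\varphi=F(z)e^{-B|z|^2/4}$ with $F$ entire of
exponential type. There are $\varphi_n\in C_c^\infty(D(0,R_n))$ such
that $\varphi_n\to\varphi$ pointwise, $|\varphi_n|\leq Ce^{-c|y|^2}$, and
\begin{align}
\int\big(1-B_n-\mu_n^2|u_n|^2\big)u_n\bar\varphi_n&=o(\mu_n^2)\,,\label{eq:test1}\\
\int\big(|\nabla_{\Ab_n}\varphi_n|^2-B_n|\varphi_n|^2\big)&=o(\mu_n^2)\,.\label{eq:test2}
\end{align}
\end{lem}

\begin{proof}
For $|y|<R_n-1$, \eqref{eq:grad} gives
$|\nabla_{\Ab_n}u_n|\leq Ce^{\eta_n|y|}$. The second equation in
\eqref{eq:EL} then gives $|\nabla h_n|\leq C\kappa_n^{-2}\mu_n^2e^{2|y|}$.
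By \eqref{eq:gauge},
\[
\Ab_n=B_n\Ab_0+\mathbf a_n\,,\qquad
|\mathbf a_n|+|\nabla\mathbf a_n|\leq C\kappa_n^{-2}\mu_n^2e^{3|y|}\,.
\]
The convergence of $u_n$ and the properties of $u$ follow by elliptic
regularity.

Let $\chi_n$ equal $1$ in $D(0,R_n/2)$, vanish outside $D(0,R_n/2+1)$,
and have uniformly bounded derivatives. Put
$\varphi_n=\chi_nFe^{-B_n|z|^2/4}$. The operator
$-\nabla^2_{B_n\Ab_0}-B_n$ annihilates $Fe^{-B_n|z|^2/4}$, and
$B_n\geq\frac14$. So $r_n=(-\nabla_{\Ab_n}^2-B_n)\varphi_n$ satisfies
\[
|r_n|\leq C\big(\kappa_n^{-2}\mu_n^2+e^{-cR_n^2}\big)e^{-c|y|^2}
=o(\mu_n^2)\,e^{-c|y|^2}\,,
\]
where we used $\mu_n\geq e^{-R_n}$. The left sides of \eqref{eq:test1}
and \eqref{eq:test2} are $\int u_n\bar r_n$ and $\int\varphi_n\bar r_n$
respectively.
\end{proof}

\section{Exponential decay of the order parameter}\label{s:decay}

We first bound $|\psi|$ at points where it is maximal up to a slowly
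growing weight.

\begin{prop}\label{prop:point}
There are $\eta_0\in(0,1]$, $C_1\geq1$ and $\kappa_0$ with the following
property. Let $(\psi,\Ab)$ be a critical point with
$\kappa\geq\kappa_0$, and let $x\in U$ satisfy
\[
d(x)\geq C_1\,,\qquad|\psi(x)|\geq e^{-d(x)}\,,\qquad
|\psi(x')|\leq|\psi(x)|\,e^{\eta_0|x'-x|}\quad(x'\in U)\,.
\]
Then $|\psi(x)|^2\leq C_1(1-h(x))$.
\end{prop}

\begin{proof}
Suppose that for each $n$ the statement fails with $\eta_0=1/n$ and
$C_1=\kappa_0=n$. Apply Lemma~\ref{lem:blow} with $R_n=d(x_n)$,
$\mu_n=|\psi_n(x_n)|$ and $C_0=1$. Then $1-B_n<\mu_n^2/n$, so $B\geq1$.
Also $|u|\leq1=|u(0)|$. We show that $u=0$, which is a contradiction.

{\bf Case 1: $(B,\mu)\neq(1,0)$.} We multiply \eqref{eq:limeq} by
$\chi^2\bar u$, where $\chi$ is a cut-off function, and use
$-\nabla_{B\Ab_0}^2\geq B$. This gives
\[
\int\chi^2\big((B-1)|u|^2+\mu^2|u|^4\big)\leq\int|\nabla\chi|^2|u|^2\,.
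\]
Take $\chi=1$ in $D(0,R)$, supported in $D(0,2R)$, with
$|\nabla\chi|\leq C/R$. The right side is bounded as $R\to\infty$, so
$u\in L^4$. The right side is then at most $CR^{-1}\|u\|_4^2$, and $u=0$.

{\bf Case 2: $(B,\mu)=(1,0)$.} Now $u\in\mathcal H$ by
Lemma~\ref{lem:Liou}\,(1). Let $s_n=|1-B_n|+\mu_n^2$. Along a
subsequence, $(B_n-1)/s_n\to a_1$ and $\mu_n^2/s_n\to a_2$. Since
$1-B_n<s_n/n$, we have $a_1\geq0$, and so $a_1+a_2=1$. Dividing
\eqref{eq:test1} by $s_n$, we obtain by dominated convergence
\[
\int(a_1+a_2|u|^2)u\bar\varphi=0\qquad(\varphi\in\mathcal T)\,.
\]
The choices $F(z)=e^{z\bar\zeta/2}$, $\zeta\in\C$, show that
$\Pi((a_1+a_2|u|^2)u)=0$. Lemma~\ref{lem:Liou}\,(2) gives $u=0$.
\end{proof}

\begin{thm}\label{thm:decay}
There are positive constants $C$, $\eta$ and $\kappa_0$ such that every
critical point with $\kappa\geq\kappa_0$ satisfies, in $\overline U$,
\begin{align}
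|\psi|+|\nabla_\Ab\psi|&\leq C\big(\delta_+^{1/2}+e^{-\eta d}\big)\,,\label{eq:decay}\\
|h-h_*|&\leq C\big(\kappa^{-1}\delta_++\kappa^{-2}e^{-\eta d}\big)\,.\label{eq:hdecay}
\end{align}
\end{thm}

\begin{proof}
{\bf Step 1.} {\it The weight.} Choose $r_0<\dist(x_0,\partial\Omega)$
so small that tubular coordinates are valid up to distance $2r_0$ from
$\partial\Omega$. The set $\{\dist(\cdot,\partial\Omega)\geq r_0\}$ is
then smooth and connected. Let
\[
\tilde d=\min(d,r_0\kappa)\,,\qquad w=\delta_+^{1/2}+e^{-\eta_0\tilde d}\,.
\]
We have $w(x')\leq w(x)e^{\eta_0|x'-x|}$ for all $x,x'\in\overline U$.
Join each $x\in\overline U$ to $\kappa x_0$ by a path $\mathcal C_x$ of
length at most $C\kappa$, which follows the inward normal until
$d\geq r_0\kappa$ and then stays in that region. On $\mathcal C_x$ we
have $w\leq w(x)$.

{\bf Step 2.} {\it The weighted maximum.} Let
$M_0=\max_{\overline U}|\psi|/w$ be attained at $x$, and suppose that
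$M_0>e^{C_1}$. Since $1\geq|\psi(x)|=M_0w(x)\geq M_0e^{-d(x)}$, the
point $x$ satisfies the hypotheses of Proposition~\ref{prop:point}. By
\eqref{eq:EL} and \eqref{eq:grad},
\[
|\nabla h|\leq C\kappa^{-2}M_0^2w^2\leq C\kappa^{-2}|\psi(x)|^2\quad\text{on }\mathcal C_x\,.
\]
Consequently
\[
|\psi(x)|^2\leq C_1(1-h(x))\leq C_1\delta+C\kappa^{-1}|\psi(x)|^2\,.
\]
For large $\kappa$ this forces $\delta>0$ and
$M_0^2\delta\leq|\psi(x)|^2\leq2C_1\delta$. So $M_0\leq C$ in all cases.

{\bf Step 3.} {\it Conclusion.} By Step~2, \eqref{eq:grad} and the bound
$|\nabla_\Ab\psi|\leq C$, we have $|\psi|+|\nabla_\Ab\psi|\leq Cw$ in
$\overline U$. We integrate $|\nabla h|\leq C\kappa^{-2}w^2$ along
$\mathcal C_x$, where $x$ is now arbitrary, and get
\[
|h(x)-h_*|\leq C\kappa^{-2}\big(\kappa\delta_++e^{-2\eta_0\tilde d(x)}
+\kappa e^{-2\eta_0r_0\kappa}\big)\,.
\]
Since $\tilde d\geq cd$, both estimates follow with a suitable $\eta$.
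\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
By Proposition~\ref{prop:known}\,(1), we may assume $b\leq b_1$. The
first estimate is \eqref{eq:decay}. On $\partial U$, \eqref{eq:hdecay}
gives $\delta\leq1-b+C\kappa^{-1}\delta_++C\kappa^{-2}$, which implies
the second.
\end{proof}

\section{Local estimates in the bulk}\label{s:bulk}

In the rest of the paper $(\psi,\Ab)$ is a minimizer, and $\eta$ is the
constant of Theorem~\ref{thm:decay}. In particular, $\psi$ minimizes
$\mathcal E_0$ for the given $\Ab$.

\begin{prop}\label{prop:bulk}
Consider minimizers with $\kappa_n\to\infty$ and $\delta_n>0$, and
points $x_n$ with $d(x_n)\to\infty$ and
$d(x_n)\geq\eta^{-1}|\ln\delta_n|$. In the radial gauge, a subsequence
of $\delta_n^{-1/2}\psi_n(x_n+\cdot)$ converges locally uniformly to a
function $u\not\equiv0$. We have $|u|\leq C_0$, where $C_0$ does not
depend on the sequence. If $\delta_n\to0$, then $u$ is a ground state.
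\end{prop}

\begin{proof}
Let $R_n=d(x_n)/2$ and $\mu_n=\delta_n^{1/2}$. In $D(x_n,R_n)$ we have
$e^{-\eta d}\leq e^{-\eta R_n}\leq\mu_n$. By \eqref{eq:decay}, and since
we may assume $\eta\leq1$, Lemma~\ref{lem:blow} applies with $\eta_n=0$.
By \eqref{eq:hdecay},
\begin{equation}\label{eq:Bn}
1-B_n=\mu_n^2\big(1+O(\kappa_n^{-1})\big)\,.
\end{equation}
Minimality and the first equation in \eqref{eq:EL} give
\begin{align*}
0&\leq\mathcal E_0(\psi_n+\mu_n\varphi_n)-\mathcal E_0(\psi_n)\\
&=\mu_n^2\int\big(|\nabla_{\Ab_n}\varphi_n|^2-|\varphi_n|^2\big)
+\mu_n^4\int\Big(\tfrac12|u_n+\varphi_n|^4-\tfrac12|u_n|^4
-2|u_n|^2\re(u_n\bar\varphi_n)\Big).
\end{align*}
We divide by $\mu_n^4$ and use \eqref{eq:test2} and \eqref{eq:Bn}. In the limit,
\begin{equation}\label{eq:limmin}
\int\Big(\tfrac12|u+\varphi|^4-\tfrac12|u|^4-2|u|^2\re(u\bar\varphi)-|\varphi|^2\Big)\geq0\,.
\end{equation}
This fails for $u=0$ and small $\varphi\neq0$, so $u\not\equiv0$.

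If $\delta_n\to0$, then $(B,\mu)=(1,0)$ and $u\in\mathcal H$ by
Lemma~\ref{lem:Liou}. From \eqref{eq:test1} and \eqref{eq:Bn} we get
$\int|u|^2u\bar\varphi=\int u\bar\varphi$ for $\varphi\in\mathcal T$.
Thus \eqref{eq:limmin} says that $\int(W(u+\varphi)-W(u))\geq0$.
\end{proof}

\begin{thm}\label{thm:bulk}\leavevmode
\begin{enumerate}
\item There is $c>0$ such that, for large $\kappa$, every minimizer with
$\delta\geq\kappa^{-4}$ satisfies $\langle\rho\rangle_{\kappa\omega}\geq c\,\delta$.
\item Let $\kappa\to\infty$ and $\delta\to0_+$. If $K\subset U$ is a
square whose side tends to infinity, and $d\geq\eta^{-1}|\ln\delta|$ in
$K$, then $\delta^{-1}\langle\rho\rangle_K\to\bA^{-1}$ and
$\delta^{-2}\langle\rho^2\rangle_K\to\bA^{-1}$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) There is $R_0$ such that $\int_{D(x,R_0)\cap U}\rho\geq\delta/R_0$
for all $x\in\kappa\omega$, $\kappa\geq R_0$ and $\delta\geq\kappa^{-4}$.
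Otherwise, counterexamples with $R_0=n$ would produce the limit $u=0$ in
Proposition~\ref{prop:bulk}. We sum this bound over $c\kappa^2$ disjoint
discs contained in $\kappa\omega$.

(2) Given $\epsilon>0$, take $R$ from Theorem~\ref{thm:tdl}. Eventually,
the means of $\rho/\delta$ and $\rho^2/\delta^2$ over every square of
side $R$ in $K$, parallel to $K$, are within $2\epsilon$ of $\bA^{-1}$.
Otherwise we could blow up at the centers of exceptional squares, with
axes parallel to their sides, and Proposition~\ref{prop:bulk} would
contradict Theorem~\ref{thm:tdl}. These squares tile $K$ up to a set of
relative measure $o(1)$, on which $\rho\leq C\delta$ by \eqref{eq:decay}.
\end{proof}

\section{Energy bounds in the boundary layer}\label{s:layer}

It remains to express $\delta$ in terms of $\kappa$ and $b$.

\subsection{Preliminaries}
Let $L=\kappa|\partial\Omega|$, $T=2\eta^{-1}\ln\kappa$ and
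$\Sigma=\{x\in U:d(x)<T\}$. In $\{d\leq T+1\}$ we use the coordinates
$t=d$ and $s\in\R/L\Z$, the counterclockwise arc length on $\partial U$.
Let $\nu=\nabla d$, and let $\tau$ be the unit vector for which
$(\tau,\nu)$ is positively oriented. If $k_0(s)$ is the curvature of
$\partial U$, then the curve $\Gamma_t=\{d=t\}$ has curvature
$k=k_0/(1-tk_0)=O(\kappa^{-1})$, and
\[
\curl\tau=-\Div\nu=k\,,\qquad\nabla s=(1+tk)\tau\,,\qquad ds\,dt=(1+tk)\,dx\,.
\]
We write $[\varphi](t)$ for the integral of $\varphi$ over $\Gamma_t$
with respect to arc length. Then $[1]=L-2\pi t$ and $[k]=2\pi$. For a
function $\varphi$ and a vector field $\mathbf F$,
\begin{equation}\label{eq:ddt}
[\varphi]'=[\partial_\nu\varphi-k\varphi]\,,\qquad
[\mathbf F\cdot\nu]'=[\Div\mathbf F]\,,\qquad
[\mathbf F\cdot\tau]'=-[\curl\mathbf F]\,.
\end{equation}

Let $j=\jb\cdot\tau$. The \emph{surface current} is
\[
I=\int_0^T\!\!\int_0^Lj\,ds\,dt=\int_\Sigma\jb\cdot\nabla s\,dx\,.
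\]
By \eqref{eq:EL}, $j=\kappa^2\partial_th$. Thus
$I=\kappa^2\int_0^L(h(s,T)-b)\,ds$. Since $e^{-\eta T}=\kappa^{-2}$,
\eqref{eq:hdecay} yields
\begin{equation}\label{eq:ampere}
|\partial\Omega|\,\kappa^3(1-b-\delta)=I+O\big(\kappa^2\delta_++\kappa^{-1}\big)\,.
\end{equation}

\subsection{A rough bound}
We compare $\psi$ with the functions obtained by changing its winding
number in the layer by one.

\begin{prop}\label{prop:rough}
Let $G\in C_c^\infty([0,\infty);\R)$. For large $\kappa$, every
minimizer satisfies
\begin{equation}\label{eq:IG}
|I|\leq\frac\pi L\int_\Sigma\Big(\rho|\nabla s|^2+4G(t)\,\jb\cdot\nabla s
+\rho\,G'(t)^2+2\rho^2G(t)^2\Big)dx+C_G\kappa^{-1}+C\kappa^2\delta_+\,.
\end{equation}
Moreover,
\begin{equation}\label{eq:rough}
|\delta-(1-b)|\leq C\big(\kappa^{-3}+\kappa^{-1}\delta_+\big)\,.
\end{equation}
\end{prop}

\begin{proof}
For smooth $\Xi:\overline U\to\C$, testing \eqref{eq:rho} with
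$|\Xi|^2-1$ gives
\begin{equation}\label{eq:LM}
\mathcal E_0(\Xi\psi)-\mathcal E_0(\psi)=\int_U\Big(\rho|\nabla\Xi|^2
+2\jb\cdot\im(\bar\Xi\nabla\Xi)+\frac12\rho^2(1-|\Xi|^2)^2\Big)\,.
\end{equation}
Let $\epsilon=\pm2\pi/L$, with the sign chosen so that $\epsilon I\leq0$.
Take $\Xi=(1+\epsilon G(t))e^{i\epsilon s}$ in $\Sigma$ and $\Xi=1$ in
$\{d\geq T+1\}$. In between, take $\Xi=\chi(t)e^{i\epsilon s}+1-\chi(t)$,
where the cut-off function $\chi$ has bounded derivative. By
\eqref{eq:decay}, this intermediate region contributes
$O(\kappa\delta_++\kappa^{-3})$ to \eqref{eq:LM}.

In $\Sigma$ we have
$\im(\bar\Xi\nabla\Xi)=\epsilon(1+\epsilon G)^2\nabla s$. So $\Sigma$
contributes $2\epsilon I+\epsilon^2\mathcal J+O_G(\kappa|\epsilon|^3)$,
where $\mathcal J$ is the integral in \eqref{eq:IG}. The sum of the
contributions is non-negative. Dividing by $2|\epsilon|$, we get
\eqref{eq:IG}.

For $G=0$, \eqref{eq:decay} gives $\mathcal J\leq CL(1+T\delta_+)$.
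Hence $|I|\leq C+C\kappa^2\delta_+$, and \eqref{eq:rough} follows from
\eqref{eq:ampere}.
\end{proof}

\subsection{Matching upper and lower bounds}
Until the end of Section~\ref{s:quant}, we fix $\Lambda>0$ and assume
\begin{equation}\label{eq:window}
|b-1|\leq\Lambda\kappa^{-3}\,.
\end{equation}
Constants may depend on $\Lambda$. By \eqref{eq:rough},
$|\delta|\leq C\kappa^{-3}$. Theorem~\ref{thm:decay} now gives
\begin{equation}\label{eq:wb}
\rho+|\nabla_\Ab\psi|^2\leq
\begin{cases}Ce^{-\eta t}&\text{in }\Sigma\,,\\
C\kappa^{-3}&\text{in }U\setminus\Sigma\,,\end{cases}
\qquad|h-1|\leq C\kappa^{-2}\,,\qquad\int_U|h-1|\leq C\kappa^{-1}\,.
\end{equation}
We measure the deviation of $\psi$ from the one dimensional profile by
\[
Q_1=\tau\cdot\nabla_\Ab\psi-iv\psi\,,\qquad
Q_2=\nu\cdot\nabla_\Ab\psi-p\psi\,,\qquad\sigma=\rho-f^2\,,
\]
where $f$, $v$, $p$ and $\theta$ are evaluated at $t$. We also set
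\[
|Q|^2=|Q_1|^2+|Q_2|^2\,,\qquad\qb=\jb-v\rho\,\tau\,,\qquad
q=\qb\cdot\tau=\im(\bar\psi Q_1)\,.
\]

\begin{lem}\label{lem:id}
For every smooth function $\psi$ in $\Sigma$,
\begin{align}
|\nabla_\Ab\psi|^2-\rho+f^2\rho&=|Q|^2+2vq+kp\rho+\Div(p\rho\,\nu)\,,\label{eq:id1}\\
2\im(\bar Q_1Q_2)&=\curl\qb+2pq+(h-1+kv)\rho\,.\label{eq:id2}
\end{align}
\end{lem}

\begin{proof}
Expanding the squares, we find
$|\nabla_\Ab\psi|^2=|Q|^2+2vq+(v^2-p^2)\rho+p\,\partial_\nu\rho$. Since
$\Div(p\rho\nu)=p'\rho+p\,\partial_\nu\rho-kp\rho$, \eqref{eq:id1}
follows from \eqref{eq:ptheta}.

Let $P_1,P_2$ be the components of $\nabla_\Ab\psi$ in the frame
$(\tau,\nu)$. We have $\curl\jb=2\im(\bar P_1P_2)-h\rho$ and
\[
2\im(\bar Q_1Q_2)=2\im(\bar P_1P_2)+2pq+v\,\partial_\nu\rho\,,\qquad
\curl(v\rho\,\tau)=-\rho-v\,\partial_\nu\rho+kv\rho\,.
\]
These three formulas give \eqref{eq:id2}.
\end{proof}

\begin{prop}\label{prop:X}
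Under \eqref{eq:window}, for each fixed $R>0$ and large $\kappa$,
\begin{equation}\label{eq:X}
\int_\Sigma\big(\sigma^2+|Q_2-iQ_1|^2\big)\leq\frac C\kappa\,,\qquad
\int_{\{d<R\}}|Q|^2\leq\frac{C_R}\kappa\,.
\end{equation}
\end{prop}

\begin{proof}
{\bf Step 1.} {\it Decomposition of the energy.} Let
\[
\mathcal X=(1-\theta)|Q|^2+\theta|Q_2-iQ_1|^2+\tfrac12\sigma^2
=|Q|^2-2\theta\im(\bar Q_1Q_2)+\tfrac12\sigma^2\,,
\]
and $X(\psi)=\int_\Sigma\mathcal X$. Since $0\leq\theta<1$ and
$|Q_2-iQ_1|^2\leq2|Q|^2$, it suffices to prove $X(\psi)\leq C/\kappa$.
By \eqref{eq:id2} and \eqref{eq:ptheta},
\[
\curl(\theta\qb)=\theta\curl\qb-\theta'q
=2\theta\im(\bar Q_1Q_2)+2vq-\theta(h-1+kv)\rho\,.
\]
We use this to eliminate $2vq$ from \eqref{eq:id1}. With
$a=k(p+\theta v)+\theta(h-1)$, the result is
\begin{equation}\label{eq:split}
|\nabla_\Ab\psi|^2-\rho+\tfrac12\rho^2=\mathcal X-\tfrac12f^4+a\rho
+\Div(p\rho\,\nu)+\curl(\theta\qb)\,.
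\end{equation}

{\bf Step 2.} {\it Lower bound.} Integrate \eqref{eq:split} over
$\Sigma$. The boundary terms vanish on $\partial U$, because
$p(0)=\theta(0)=0$. On $\Gamma_T$ they are $O(T\kappa^{-2})$, by
\eqref{eq:wb} and Lemma~\ref{lem:1D}. The energy in $U\setminus\Sigma$
is at least $-\int_{U\setminus\Sigma}\rho\geq-C/\kappa$. Thus
\begin{equation}\label{eq:lb}
\mathcal E_0(\psi)\geq X(\psi)+\int_\Sigma\big(a\rho-\tfrac12f^4\big)-\frac C\kappa\,.
\end{equation}

{\bf Step 3.} {\it Upper bound.} Define a phase $\vartheta$ on
$\partial U$ by $\partial_s\vartheta=\Ab\cdot\tau+\alpha+\epsilon$. Here
the constant $\epsilon$, with $|\epsilon|\leq\pi/L$, is chosen to make
$e^{i\vartheta}$ single valued. Extend $\vartheta$ by
$\partial_t\vartheta=\Ab\cdot\nu$. Then
$\nabla\vartheta-\Ab=\tilde v\tau$ for a function $\tilde v$, and
$\curl(\tilde v\tau)=-h$. Integrating this equation in $t$, we get
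\[
(1-tk_0)\tilde v=\alpha+\epsilon+\int_0^t(1-t'k_0)\,h(s,t')\,dt'\,,
\qquad\text{so}\quad|\tilde v-v|\leq\frac{C(1+t^2)}\kappa\,.
\]
Let $\phi=f(t)e^{i\vartheta}$, cut off in $\{T\leq t\leq T+1\}$. In that
region $f$ and $f'$ are smaller than any power of $\kappa^{-1}$, by
Lemma~\ref{lem:1D}. The quantities associated with $\phi$ in $\Sigma$
are $Q_1=i(\tilde v-v)\phi$, $Q_2=0$ and $\sigma=0$. Hence
$X(\phi)\leq C/\kappa$, and \eqref{eq:split} applied to $\phi$ gives
\begin{equation}\label{eq:ub}
\mathcal E_0(\psi)\leq\mathcal E_0(\phi)\leq
\int_\Sigma\big(af^2-\tfrac12f^4\big)+\frac C\kappa\,.
\end{equation}

{\bf Step 4.} {\it Conclusion.} By \eqref{eq:lb} and \eqref{eq:ub},
$X(\psi)\leq C/\kappa-\int_\Sigma a\sigma$. The term
$\int_\Sigma\theta(h-1)\sigma$ is $O(\kappa^{-1})$ by \eqref{eq:wb}.
Lemma~\ref{lem:1D} gives $|p+\theta v|\leq C(1+t)f^2$, so
$\|k(p+\theta v)\|_{L^2(\Sigma)}\leq C\kappa^{-1/2}$. Therefore
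$X(\psi)\leq C/\kappa+C(X(\psi)/\kappa)^{1/2}$, and $X(\psi)\leq C/\kappa$.
\end{proof}

Note that $j-vf^2=q+v\sigma$. Using \eqref{eq:X} for $t<R$ and
\eqref{eq:wb} for $t\geq R$, and then letting $R\to\infty$, we obtain
\begin{equation}\label{eq:mean}
\frac1L\int_\Sigma(1+t^2)\big(|\rho-f^2|+|j-vf^2|\big)\,dx\to0
\qquad(\kappa\to\infty)\,.
\end{equation}

\section{Quantization of the surface current}\label{s:quant}

\begin{thm}\label{thm:current}
As $\kappa\to\infty$, uniformly over the minimizers that satisfy
\eqref{eq:window},
\begin{gather}
|I|\leq\pi S+o(1)\,,\qquad
\dist\big(S^{-1}I+\Phi(\kappa),\,2\pi\Z\big)=o(1)\,,\label{eq:quant}\\
\int_Uh=|\Omega|\,\kappa^2(1-\delta)
-\frac{|\partial\Omega|}\kappa\int_0^\infty tvf^2\,dt+o(\kappa^{-1})\,.\label{eq:flux}
\end{gather}
\end{thm}

\begin{proof}
{\bf Step 1.} {\it The bound on $I$, and the flux.} By \eqref{eq:mean},
the right side of \eqref{eq:IG} converges to $\pi$ times the integral in
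Lemma~\ref{lem:S}. Taking the infimum over $G$ gives the first part of
\eqref{eq:quant}.

By \eqref{eq:hdecay}, $h-h_*=O(\kappa^{-4})$ in $U\setminus\Sigma$. In
$\Sigma$ we then have $h-h_*=-\kappa^{-2}\int_t^Tj\,dt'+O(\kappa^{-4})$.
Thus
\[
\int_U(h-h_*)=-\kappa^{-2}\int_0^T\!\!\int_0^L\big(t-\tfrac12k_0t^2\big)j\,ds\,dt
+O(\kappa^{-2})\,,
\]
and \eqref{eq:flux} follows from \eqref{eq:mean}.

For the second part of \eqref{eq:quant}, it is enough to show that every
sequence of minimizers with $\kappa\to\infty$ has a subsequence along
which it holds.

{\bf Step 2.} {\it A system of differential equations.} On $[0,T]$ define
\[
Y=[q]\,,\qquad Z=[\re(\bar\psi Q_2)]=\big[\tfrac12\partial_\nu\rho-p\rho\big]\,,\qquad
M=[\sigma]\,.
\]
Then $Z(0)=0$. We differentiate by means of \eqref{eq:ddt}, using
\eqref{eq:id2} for $Y$, and \eqref{eq:rho} and \eqref{eq:id1} for $Z$:
\begin{equation}\label{eq:ODE}
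\begin{aligned}
Y'&=2pY+v[k\rho]+\big[(h-1)\rho-2\im(\bar Q_1Q_2)\big]\,,\\
Z'&=2vY+f^2M+p[k\rho]+\big[|Q|^2+\sigma^2\big]\,,\\
M'&=2pM+2Z-[k\sigma]\,.
\end{aligned}
\end{equation}
Here $[k\rho]=2\pi f^2+[k\sigma]$. Observe also that
$Y+Z=[\re(\bar\psi(Q_2-iQ_1))]$. The curves $\Gamma_t$ have length
$O(\kappa)$. So \eqref{eq:X}, \eqref{eq:wb} and the Cauchy--Schwarz
inequality show that $Y$ and $Z$ are bounded in $L^2(0,1)$, and that
\begin{equation}\label{eq:tails}
\|M\|_{L^2(0,T)}\leq C\,,\qquad\|[k\sigma]\|_{L^2(0,T)}\leq\frac C\kappa\,,\qquad
\int_R^T|Y+Z|\,dt\leq Ce^{-\eta R/2}\quad(0\leq R\leq T)\,.
\end{equation}
By \eqref{eq:X} and \eqref{eq:wb}, the last bracket in each line of
\eqref{eq:ODE} tends to $0$ in $L^1(0,R)$ for fixed $R$. Thus
\eqref{eq:ODE} is a fixed affine system, perturbed by terms that tend to
$0$ in $L^1_{\rm loc}$. By variation of constants, the bound in
$L^2(0,1)$ implies that the initial values are bounded. Along a
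subsequence, $(Y,Z,M)$ therefore converges locally uniformly on
$[0,\infty)$ to a solution of
\begin{equation}\label{eq:ODElim}
\begin{aligned}
Y_\infty'&=2pY_\infty+2\pi vf^2\,,\\
Z_\infty'&=2vY_\infty+f^2M_\infty+2\pi pf^2\,,\qquad Z_\infty(0)=0\,,\\
M_\infty'&=2pM_\infty+2Z_\infty\,.
\end{aligned}
\end{equation}
By \eqref{eq:tails}, $M_\infty\in L^2(\R_+)$ and
$Y_\infty+Z_\infty\in L^1(\R_+)$.

{\bf Step 3.} {\it Solution of the limiting system.} The first equation
gives, for some $y_0\in\R$,
\begin{equation}\label{eq:Y}
Y_\infty=f^2(y_0+2\pi V)\,.
\end{equation}
It follows that $Z_\infty$ and $Z_\infty'$ are integrable, so
$Z_\infty(t)=-\int_t^\infty Z_\infty'$. By \eqref{eq:gauss}, this yields
$|Z_\infty|\leq C(1+t)^3f^2$.

Let $u=M_\infty/(2f)$. The third equation reads $f^2(u/f)'=Z_\infty$.
Hence $|u|+|u'|\leq C(1+t)^5f$ and $u'(0)=0$. It also gives
$Z_\infty'=fu''-f''u$, so the second equation becomes
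\[
\mathcal Lu=-2vf(y_0+2\pi V)-2\pi f'\,,
\]
with $u$ in the domain of $\mathcal L$. Since
$\int vM_\infty=\int2vfu=-\int g\,\mathcal Lu$, the definitions in
\eqref{eq:S} give
\begin{equation}\label{eq:limI}
\int_0^\infty(Y_\infty+vM_\infty)\,dt
=\int_0^\infty\big((f^2+2vfg)(y_0+2\pi V)+2\pi f'g\big)\,dt=S(y_0-\gamma)\,.
\end{equation}

{\bf Step 4.} {\it The limit of $I$.} We write $j=vf^2+q+v\sigma$ and
$ds\,dt=(1+tk)\,dx$, and obtain
\[
I=L\int_0^Tvf^2\,dt+\int_\Sigma tk\,(j-vf^2)\,dx+\int_0^T(Y+vM)\,dt\,.
\]
The first term tends to $0$ by \eqref{eq:f} and \eqref{eq:gauss}, and
the second by \eqref{eq:mean}. To treat the tail of the third, we use
the last line of \eqref{eq:ODE} in the form
\[
Y+vM=(Y+Z)+(v+p)M-\tfrac12M'-\tfrac12[k\sigma]\,.
\]
We have $M(T)=O(\kappa^{-2})$ by \eqref{eq:wb}. So \eqref{eq:tails}
gives, for fixed $R$,
\[
\limsup_{\kappa\to\infty}\Big|\int_R^T(Y+vM)\,dt\Big|
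\leq Ce^{-\eta R/2}+C\|v+p\|_{L^2(R,\infty)}+\tfrac12|M_\infty(R)|\,.
\]
The right side tends to $0$ as $R\to\infty$, by Lemma~\ref{lem:1D} and
Step~3. In view of \eqref{eq:limI}, we conclude that $I\to S(y_0-\gamma)$.

{\bf Step 5.} {\it The winding number.} By \eqref{eq:X}, there is
$t=t_\kappa\in(0,1)$ such that $[|Q|^2+\sigma^2](t)\leq C/\kappa$. As
$\partial_\tau\sigma=2\re(\bar\psi Q_1)$, we have
\[
\sup_{\Gamma_t}\sigma^2\leq\frac{[\sigma^2]}{[1]}+2\big[|\sigma\,\partial_\tau\sigma|\big]
\leq\frac C\kappa\,.
\]
So $\rho\geq c$ on $\Gamma_t$. Let $m\in\Z$ be the winding number of
$\psi$ on this curve. Stokes' formula gives
$[j/\rho]=2\pi m-\int_{\{d>t\}}h$, and $\{d>t\}$ has area
$|U|-Lt+\pi t^2$. Using \eqref{eq:wb}, we find
\begin{align*}
[q/\rho]&=2\pi m-\big(|U|-Lt+\pi t^2\big)-(t+\alpha)(L-2\pi t)+O(\kappa^{-1})\\
&=2\pi m-|U|-\alpha L+2\pi V(t)+O(\kappa^{-1})\,.
\end{align*}
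On the other hand,
$Y/f^2-[q/\rho]=[q\sigma/(\rho f^2)]=O(\kappa^{-1})$ at this value of
$t$. Comparing with \eqref{eq:Y}, we obtain
$2\pi m-|U|-\alpha L\to y_0$. By Step~4 and \eqref{eq:Phi},
\[
I=S\big(2\pi m-\Phi(\kappa)\big)+o(1)\,.\qedhere
\]
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:sides}}

\subsection*{Step 1: Reduction to a window}
Let $\kappa$ be large. By \eqref{eq:decay} and
Theorem~\ref{thm:bulk}\,(1), and because $N\geq2$,
\begin{equation}\label{eq:dich}
\text{a minimizer is a surface state if }\delta\leq0\,,\quad
\text{and a bulk state if }\delta\geq\kappa^{-7/2}\,.
\end{equation}
Write $H=\kappa+\xi\kappa^{-2}$, that is, $b=1+\xi\kappa^{-3}$. By
\eqref{eq:rough}, there is $\Lambda_0$ such that $\delta\geq\kappa^{-3}$
when $\xi\leq-\Lambda_0$, and $\delta<0$ when $\xi\geq\Lambda_0$. The
latter also holds for $b>b_1$, where $\psi=0$. Thus both fields in
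\eqref{eq:def} correspond to values $|\xi|\leq\Lambda_0$. For bounded
$\xi$, \eqref{eq:ampere} reads
\begin{equation}\label{eq:final}
\kappa^3\delta=-\xi-\frac I{|\partial\Omega|}+o(1)\,.
\end{equation}

\subsection*{Step 2: Asymptotics of the critical field}
Assertion (2) of Theorem~\ref{thm:main} follows from \eqref{eq:dich},
\eqref{eq:final} and the bound $|I|\leq\pi S+o(1)$.

Now assume \eqref{eq:nonres}. Every number congruent to $\Phi(\kappa)$
modulo $2\pi$, other than $\{\Phi(\kappa)\}$, has modulus at least
$\pi+\epsilon$. The two parts of \eqref{eq:quant} therefore give
$I=-S\{\Phi(\kappa)\}+o(1)$. Hence, uniformly for bounded $\xi$,
\begin{equation}\label{eq:final2}
\kappa^3\delta=\frac S{|\partial\Omega|}\{\Phi(\kappa)\}-\xi+o(1)\,.
\end{equation}
Together with \eqref{eq:dich}, this proves \eqref{eq:main}.

\subsection*{Step 3: Sharpness of the transition}
Here we do not assume \eqref{eq:nonres}. We claim that, for each
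$\epsilon>0$ and all large $\kappa$,
\begin{equation}\label{eq:claim}
\begin{gathered}
\text{if some minimizer at }\xi\text{ has }\delta<\kappa^{-7/2},\\
\text{then every minimizer at any }\xi'\geq\xi+\epsilon\text{ has }\delta'<0\,.
\end{gathered}
\end{equation}
Suppose that this fails along a sequence $\kappa\to\infty$. By Step~1,
$\xi$ and $\xi'$ lie in $[-\Lambda_0,\Lambda_0]$. Fix
$0<\epsilon_1<\min(\epsilon,2\pi S/|\partial\Omega|)$ and take a third
minimizer at $\xi''=\xi+\epsilon_1$.

The total flux of minimizers is non-decreasing in $b$. Indeed, given
minimizers of \eqref{eq:scaled} at $b$ and $b'$, use each as a
competitor for the other and add the two inequalities. This gives
$(b'-b)\int_U(h'-h)\geq0$. In our situation,
$\int_Uh\leq\int_Uh''\leq\int_Uh'$. By \eqref{eq:flux},
\[
\kappa^{-1/2}>\kappa^3\delta\geq\kappa^3\delta''-o(1)\geq\kappa^3\delta'-o(1)\geq-o(1)\,.
\]
So $\kappa^3\delta$ and $\kappa^3\delta''$ tend to $0$, and
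\eqref{eq:final} gives
$I-I''\to\epsilon_1|\partial\Omega|\in(0,2\pi S)$. But \eqref{eq:quant}
implies $\dist(I-I'',2\pi S\Z)\to0$. This contradiction proves
\eqref{eq:claim}.

By the definition of $H_{c_2}$, there is a surface state at some field
below $H_{c_2}(\kappa)+\frac\epsilon2\kappa^{-2}$. It has
$\delta<\kappa^{-7/2}$ by \eqref{eq:dich}. Applying \eqref{eq:claim}
with $\epsilon/2$, we see that all minimizers with
$H\geq H_{c_2}(\kappa)+\epsilon\kappa^{-2}$ have $\delta<0$. With
\eqref{eq:decay}, this proves assertion (1) of Theorem~\ref{thm:sides}.

These minimizers are surface states for any other fixed choice of
$\omega$ and $N$ as well. Thus the upper field for one choice exceeds
the lower field for the same or another choice by at most
$\epsilon\kappa^{-2}$. Also $H_{c_2}\leq\overline H_{c_2}$ for each
choice, since all minimizers above $\overline H_{c_2}$ are surface
states. As $\epsilon$ is arbitrary, this proves assertion (1) of
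Theorem~\ref{thm:main}.

\subsection*{Step 4: The density below the transition}
Under the hypotheses of Theorem~\ref{thm:sides}\,(2), we have
\begin{equation}\label{eq:last}
\delta=\frac{H_{c_2}(\kappa)-H}\kappa\,\big(1+o(1)\big)\,.
\end{equation}
To see this, pass to a subsequence along which $\xi\to-\infty$ or $\xi$
is bounded. In the first case, \eqref{eq:last} follows from
\eqref{eq:rough} and $H_{c_2}(\kappa)=\kappa+O(\kappa^{-2})$. In the
second, it follows from \eqref{eq:final2}, \eqref{eq:main} and
$H_{c_2}(\kappa)-H\geq\epsilon\kappa^{-2}$.

In particular $\delta\to0$ and $\delta\geq\kappa^{-4}$. If
$\dist(K,\partial\Omega)\geq4\eta^{-1}\kappa^{-1}\ln\kappa$, then
$d\geq\eta^{-1}|\ln\delta|$ in the rescaled square $\kappa K$, whose
side tends to infinity. Theorem~\ref{thm:bulk}\,(2) and \eqref{eq:last}
give assertion (2) of Theorem~\ref{thm:sides}.\qed

\end{document}
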